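\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title[A counterexample to the Ein--K\"uchle--Lazarsfeld conjecture]{Roots of line bundles and a counterexample to the Ein--K\"uchle--Lazarsfeld conjecture}
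\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth complex projective variety with a nef and big line bundle whose Seshadri constant is less than one at every point. This disproves a conjecture of Ein, K\"uchle and Lazarsfeld. The main tool is a description, in terms of the Chow ring, of the degrees of the covers on which a line bundle acquires a root.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a nef line bundle $L$ on a smooth complex projective variety $X$. Its Seshadri constant at a point $x$, as defined by Demailly \cite{Dem92}, is
\[
s_x(L)=\inf_{C\ni x}\frac{L\cdot C}{\mult_x C},
\]
where $C$ runs over irreducible curves. Equivalently, it is the largest $t$ for which $\pi^*L-tE$ is nef on the blow-up at $x$. Every subvariety $V\ni x$ of positive dimension gives an upper bound \cite[Proposition 5.1.9]{Laz04}:
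\begin{equation}\label{eq upper}
s_x(L)^{\dim V}\leq \frac{L^{\dim V}\cdot V}{\mult_x V}.
\end{equation}

Examples of Miranda show that $s_x(L)$ can be arbitrarily small at special points, even for ample $L$. At a very general point the situation is different. There Ein and Lazarsfeld \cite{EL93} proved that $s_x(L)\geq 1$ for ample line bundles on surfaces, and Ein, K\"uchle and Lazarsfeld \cite{EKL95} proved that $s_x(L)\geq 1/\dim X$ for all nef and big line bundles. They proposed the following statement; see also \cite[Conjecture 7.15]{Dem96} and \cite[Conjecture 5.2.4]{Laz04}.

\begin{conj}[\cite{EKL95}]\label{conj}
If $L$ is a nef and big line bundle on a complex projective variety $X$, then $s_x(L)\geq 1$ for very general $x\in X$.
\end{conj}

The purpose of this paper is to show that the conjecture is false.

\subsection{Integral classes and roots of line bundles}

McCleerey and Xiao \cite{MX17} and Fulger \cite{Ful17} extended Seshadri constants to movable curve classes, and asked for analogues of Conjecture \ref{conj}. In that setting, integrality and positivity of a class do not force the bound $1$: Fulger noticed this for lines in Grassmannians \cite[Example 7.14]{Ful17}. We transfer a phenomenon of this kind back to divisors.

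Let $B$ be the Lagrangian Grassmannian $LG(6,12)$, with Pl\"ucker class $H$. Each point of $B$ is the vertex of a $6$-dimensional cone of degree and multiplicity $32$. On the other hand, all of the classes
\[
\Gamma_j=8(j+1)(H/2)^j
\]
are integral, and $\Gamma_6$ has degree only $28$ on these cones. By \eqref{eq upper}, it is therefore enough to find a fibration $X\to B$ and a nef line bundle on $X$ whose powers push forward to the $\Gamma_j$. This is easy with a $\Q$-divisor in place of a line bundle. However, the usual way to clear denominators, a Bloch--Gieseker cover \cite{BG71}, multiplies all the classes by a degree which is far too large. We are thus led to ask how small that degree can be.

\begin{defn}
Let $A$ be a line bundle on a projective variety $Z$, and let $S\to Z$ be a morphism from a projective variety. We say that $A$ \emph{has a $k$-th root over $S$} if its pull-back to a resolution $\widetilde S$ of $S$ lies in $k\Pic(\widetilde S)$. A \emph{cover} of $Z$ is a surjective generically finite morphism from a projective variety. The \emph{index} $I_k(Z,A)$ is the greatest common divisor of the degrees of the covers over which $A$ has a $k$-th root.
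\end{defn}

It matters here that the root is only required to exist on a resolution. It need not descend to any finite cover of $Z$.

\subsection{Main results}

\begin{thmx}\label{thm main}
In every dimension at least $3636$ there is a smooth complex projective variety $X$ with a big and semiample line bundle $L$ such that
\[
s_x(L)<1\quad\text{for every }x\in X.
\]
Moreover, for each $\delta>0$ there is such a pair, of dimension depending on $\delta$, for which a general point $x$ lies on a subvariety $V$ with $L^{\dim V}\cdot V<\delta\mult_xV$.
\end{thmx}

The proof rests on two general results. The first computes the index when $k$ has no small prime factors.

\begin{thmx}\label{thm index}
Let $A$ be a line bundle on a smooth projective variety $Z$ of dimension $d\geq1$, and let $k\geq 1$ be prime to $(2d)!$. Then an integer $K$ is divisible by $I_k(Z,A)$ if and only if there are classes $\alpha_j\in\CH^j(Z)$ with
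\[
\alpha_0=K[Z],\qquad A\cdot\alpha_j=k\,\alpha_{j+1}\quad(0\leq j<d).
\]
\end{thmx}

When the Chow ring is torsion-free, the condition says that all the classes $K(A/k)^j$ are integral. The index need not be the degree of any one cover. The second result shows that it is attained if we allow one extra dimension.

\begin{thmx}\label{thm realize}
Let $Z,A,k$ be as in Theorem \ref{thm index}, with $A$ nef, and let $K$ be a positive multiple of $I_k(Z,A)$. Then there are a smooth projective variety $X$ of dimension $d+1$, a surjective morphism $f:X\to Z$ and a nef line bundle $L$ on $X$ such that
\[
f_*(L^{j+1})=K(A/k)^j\quad\text{in }\CH^j(Z)_\Q,\text{ for all }j\geq0.
\]
If $A$ is semiample, then so is $L$.
\end{thmx}

\begin{rmk}
Our line bundles are pulled back through birational modifications, and the construction does not produce ample ones. The restriction of Conjecture \ref{conj} to ample line bundles is not settled here.
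\end{rmk}

\subsection{Relation to other work}

The bound $1/n$ of \cite{EKL95}, where $n=\dim X$, was sharpened by Nakamaye \cite{Nak05} and then by Balla\"y \cite{Bal22}, who obtained $(n+1)^{1/n-1}$. Cascini and Nakamaye \cite{CN14} obtained $1/2$ for ample line bundles on smooth threefolds.

Theorem \ref{thm index} refines the construction of \cite{BG71}, which gives $I_k(Z,A)\mid k^d$. Its proof uses pro-cdh descent for algebraic $K$-theory, due to Morrow \cite{Mor16} in characteristic zero and to Kerz, Strunk and Tamme \cite{KST18} in general. The equations in the proof of Theorem \ref{thm realize} are modelled on Godeaux's free action on the Fermat quintic. The realization of prescribed intersection numbers up to a positive multiple has been studied by Huh \cite{Huh12,Huh26}; in our problem the whole difficulty is to remove the multiple. In Section \ref{sec local} we use finite flat covers in the manner of Kresch and Vistoli \cite{KV04}, and the polarized deformations to the normal cone studied by Ross and Thomas \cite{RT07}.

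\subsection{Organization}

Section \ref{sec prel} collects the standard facts that we need. Theorems \ref{thm index} and \ref{thm realize} are proved in Section \ref{sec roots}. In Section \ref{sec local} we build a variety over the Lagrangian Grassmannian to which they apply, deduce Theorem \ref{thm main}, and list some remaining questions.

\section{Preliminaries}\label{sec prel}

Varieties are integral and projective over $\mathbb C$. We usually write line bundles additively, and omit pull-backs from the notation.

\subsection{Segre classes}

For a vector bundle $G$ with Chern roots $x_i$, let $p:\PP(G)\to Z$ be the bundle of rank one quotients, with tautological class $\xi$. Put $\sigma(G)=\sum_j\sigma_j(G)=\prod_i(1-x_i)^{-1}$. For an invertible parameter $u$,
\begin{equation}\label{eq segre}
p_*\frac1{u-\xi}=\prod_i\frac1{u-x_i},\qquad
p_*\frac1{(1-\xi)^2}=\sigma(G)\sum_i\frac1{1-x_i}.
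\end{equation}
Let $\mu$ be the blow-up of a smooth variety along a smooth subvariety $W$ of codimension $r$, with exceptional divisor $E$, and let $\nu_1,\dots,\nu_r$ be the Chern roots of the normal bundle. The formula for the Segre class of $W$ \cite[Chapter 4]{Ful98} gives, for any divisor class $L$ and any $c\in\Q$,
\begin{equation}\label{eq blowup}
\mu_*\frac1{1-L+cE}=\frac1{1-L}-\frac{c^r[W]}{(1-L)\prod_i(1-L+c\nu_i)}.
\end{equation}

\subsection{Roots}

\begin{lem}\label{lem roots}
Let $A$ be a line bundle on a variety $Z$, and let $S'\to S\to Z$ be morphisms of varieties, with $S'\to S$ surjective.
\begin{enumerate}
\item If $A$ has a $k$-th root over $S$, it has one over $S'$. The converse holds if $S'\to S$ is a cover of degree prime to $k$.
\item A line bundle on a projective scheme $C$ lies in $k\Pic(C)$ if and only if its restriction lies in $k\Pic(C_{\mathrm{red}})$.
\item $I_k(Z,A)$ divides $k^d$, where $d=\dim Z$.
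\end{enumerate}
\end{lem}

\begin{proof}
For (1), pull back and push forward divisors between smooth models. This also shows that the choice of resolution is irrelevant. For (2), the Kummer sequence embeds $\Pic(C)/k$ in $H^2_{\text{\'et}}(C,\mu_k)$, and this group is insensitive to nilpotents. For (3), choose $D$ with $A+kD$ very ample, and use it to define a finite morphism $Z\to\PP^d$. The pull-back of the coordinatewise $k$-th power map of $\PP^d$ is finite and flat of degree $k^d$ over $Z$, and $A$ has a $k$-th root over each of its components.
\end{proof}

\subsection{$K$-theory}

If $W$ is smooth of dimension $w$, then Riemann--Roch without denominators \cite[Section 15.3]{Ful98} implies that
\begin{equation}\label{eq ch}
\ch:K_0(W)[1/w!]\longrightarrow\CH^*(W)[1/w!]
\end{equation}
is a ring isomorphism. We also need the following consequence of the long exact sequence of pro-groups in \cite[Theorem A]{KST18}.

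\begin{thm}\label{thm kst}
Let $Y'\to\overline Y$ be a morphism of projective schemes which is an isomorphism over the complement of a closed subscheme $S$. Let $E$ be the inverse image of $S$. If a class in $K_0(Y')$ restricts to zero on every infinitesimal neighbourhood of $E$, then it is pulled back from $K_0(\overline Y)$.
\end{thm}

\subsection{The Lagrangian Grassmannian}\label{sec LG}

Let $B=LG(g,2g)$, of dimension $n=g(g+1)/2$. Its Picard group is generated by the Pl\"ucker class $H$. Its Chow ring $R=\bigoplus R^j$ is free of rank $2^g$ as a group. As a ring it is generated by the Chern classes of the tautological bundle $\mathcal S$, and these satisfy $c(\mathcal S)c(\mathcal S^*)=1$; see \cite{Pra91}.

\begin{lem}\label{lem divisible}
Let $\omega(j)$ be the number of ones in the binary expansion of $j$. Then $H^j\in 2^{j-\omega(j)}R$.
\end{lem}

\begin{proof}
The relation gives $c_i(\mathcal S)^2\in2R$ for $i\geq1$. Hence the square of every class of positive degree lies in $2R$. By induction $H^{2^i}\in2^{2^i-1}R$. Now multiply over the binary digits of $j$.
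\end{proof}

Fix a positive integer $\kappa$ such that
\begin{equation}\label{eq target}
\Gamma=\sum_j\Gamma_j:=\frac{\kappa}{(1-H/2)^2}=\sum_j\kappa(j+1)(H/2)^j
\end{equation}
lies in $R$. By the lemma, we can always take $\kappa\leq n+1$. For $g=6$ we can take $\kappa=8$: the only $j\leq21$ with $\omega(j)>3$ is $j=15$, and there the factor $j+1$ is even.

A point $b\in B$ is the origin of an affine chart consisting of the symmetric $g\times g$ matrices, on which the Pl\"ucker coordinates are the minors. Let $V_b$ be the closure of the locus of matrices of rank at most one. It is the projective cone with vertex $b$ over the second Veronese embedding of $\PP^{g-1}$. Hence it is normal, of dimension $g$ and degree $2^{g-1}$, and
\begin{equation}\label{eq cone}
\mult_bV_b=2^{g-1},\qquad \Gamma_g\cdot V_b=\kappa(g+1)/2 .
\end{equation}

\section{Roots of line bundles on covers}\label{sec roots}

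\subsection{The index}

We begin with a toric construction which confines the obstruction to taking a root to finitely many points. Let $P=(\PP^1)^r$ and $N=\OO(\epsilon_1,\dots,\epsilon_r)$, where $\epsilon_l=\pm1$. Let $Y=\PP(\OO\oplus N)$, with its two disjoint sections $\Sigma_+$ and $\Sigma_-$, labelled so that $\Sigma_+-\Sigma_-\sim N$.

\begin{lem}\label{lem toric}
For every $k\geq2$ there are birational toric morphisms of projective toric varieties $Y\leftarrow Y'\to\overline Y$ and a finite set $S\subset\overline Y$ such that:
\begin{enumerate}
\item $Y'\to\overline Y$ is an isomorphism over $\overline Y\setminus S$;
\item the fibre over each point of $S$ maps into $\Sigma_+$ or into $\Sigma_-$;
\item the pull-back of $N$ to $\overline Y\setminus S$ lies in $k\Pic(\overline Y\setminus S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Use coordinates $(z_1,\dots,z_r,v)$ on $\Z^{r+1}\subset\R^{r+1}$, write $z^+=\max(z,0)$, and set
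\[
\eta=v+\sum_l\epsilon_lz_l^+ .
\]
The fan of $Y$ is obtained by cutting $\R^{r+1}$ along the sets $\{z_l=0\}$ and $\{\eta=0\}$. The function $\eta$ equals $\pm1$ on the primitive vector corresponding to $\Sigma_\pm$, and vanishes on the other rays. Thus it represents the divisor $\Sigma_+-\Sigma_-$.

Let $\lambda_1,\dots,\lambda_r$ be independent random variables, where $\lambda_l=\epsilon_l$ with probability $1-1/k$, and $\lambda_l=(1-k)\epsilon_l$ with probability $1/k$. They have mean zero and never vanish. Define
\[
\eta_\lambda=v+\sum_l\lambda_lz_l^+,\qquad \phi=\mathbb E\,|\eta_\lambda| .
\]
The function $\mathbb E|v+\sum\lambda_lw_l|$ is convex in $(v,w)$. By Jensen's inequality, as a function of $w_l$ it is minimal at $0$, so it is nondecreasing for $w_l\geq0$. Therefore $\phi$ is convex. It is also rational, piecewise linear and nonnegative, and it does not vanish on any line through the origin. So its domains of linearity are the maximal cones of the fan of a projective toric variety $\overline Y$. Let $S$ be the set of torus-fixed points, and let $Y'$ be given by the common refinement of the two fans.

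Call the sets $\{\eta_\lambda=0\}$ \emph{sheets}. Near a point $p$ on no sheet, each $\eta_\lambda$ has constant sign, and this sign does not depend on $\lambda_l$ if $z_l(p)=0$. For such $l$ the term $z_l^+$ drops out of $\phi$, since $\lambda_l$ has mean zero. So $\phi$ is linear near $p$. Hence every cone $\tau$ of codimension one in the fan of $\overline Y$ is contained in the union of the sheets. As $\lambda_l\equiv\epsilon_l \pmod k$, we obtain
\begin{equation}\label{eq eta}
\eta(\tau\cap\Z^{r+1})\subset k\Z .
\end{equation}

On a region where all $z_l$ have fixed signs, $\phi$ is a positive combination of absolute values of linear forms, one of which is $\eta$. So $\phi$ is not linear near any point of $\{\eta=0\}$. Consequently $\eta$ has a constant nonzero sign on the interior of each maximal cone. This proves (2), and shows that $\eta$ does not change sign on $\tau$.

The span of $\tau$ is a graph $v=\sum a_lz_l$. Near a general point of $\tau$, the cone $\tau$ coincides with a sheet. At such a point $a_l=-\lambda_l\neq0$ if $z_l>0$, while $a_l=0$ if $z_l<0$. So $z_l$ does not change sign on $\tau$ either. Thus every non-maximal cone of $\overline Y$ lies in a cone of $Y$, which is (1). By \eqref{eq eta}, the function $\eta/k$ defines a Cartier divisor on $\overline Y\setminus S$, which is (3).
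\end{proof}

\subsubsection{Proof of Theorem \ref{thm index}}

If $f:T\to Z$ is a smooth cover with $f^*A=kL$, the classes $f_*(L^j)$ satisfy the stated relations with $K=\deg f$. Taking integer combinations gives one implication.

Conversely, suppose that the $\alpha_j$ are given. We may assume $k\geq2$. Let $W=Z\times\PP^d$, of dimension $w=2d$, let $h$ be the hyperplane class of $\PP^d$, and put
\[
N=kh-A,\qquad \alpha=\sum_{j=0}^d\alpha_jh^{d-j}\in\CH^d(W).
\]
The relations say that $N\cdot\alpha=0$. The push-forward of $\alpha$ to $Z$ is $K[Z]$.

\smallskip
\emph{Step 1: a class in $K$-theory.} By \eqref{eq ch} there are a power $D$ of $w!$ and a class $\theta\in K_0(W)$ with
\[
\ch\theta=D\alpha,\qquad \theta\cdot(1-[N^{-1}])=0 .
\]
Let $Y_W=\PP(\OO_W\oplus N)$, with sections $\Sigma_\pm$ as above, and set
\[
\vartheta=\theta\cdot(1-[\OO(-\Sigma_+)])\in K_0(Y_W).
\]
This class vanishes on $Y_W\setminus\Sigma_+$. It also vanishes on $Y_W\setminus\Sigma_-$, because there $\OO(-\Sigma_+)\cong N^{-1}$. The first term of $\ch\vartheta$ is $D\alpha\cdot\Sigma_+$, so with rational coefficients
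\begin{equation}\label{eq chern}
c_{d+1}(\vartheta)=(-1)^dd!\,D\,\alpha\cdot\Sigma_+ .
\end{equation}

\emph{Step 2: descent.} Write $N$ as a difference of two very ample line bundles. They give a finite morphism $W\to\PP^w\times\PP^w$ under which $\OO(1,-1)$ pulls back to $N$. The quotient map $(\PP^1)^w\to\PP^w$ pulls $\OO(1)$ back to $\OO(1,\dots,1)$. Put
\[
P=(\PP^1)^{2w},\qquad W'=W\times_{\PP^w\times\PP^w}P .
\]
The scheme $W'$ is finite and flat of degree $w!^2$ over $W$, and finite over $P$. On it, $N$ is the pull-back of $\OO(1,\dots,1,-1,\dots,-1)$. Apply Lemma \ref{lem toric} to this line bundle on $P$, and set $\mathcal Y=Y'\times_PW'$. There are morphisms
\[
\mathcal Y\to Y\times_PW'=Y_W\times_WW'\to Y_W .
\]

Let $\mathcal Y\to\overline{\mathcal Y}\to\overline Y$ be the Stein factorization. Let $\overline S\subset\overline{\mathcal Y}$ and $E\subset\mathcal Y$ be the inverse images of $S$. The scheme $\overline{\mathcal Y}$ is projective and $\overline S$ is finite. Since $\mathcal Y\to Y'$ is finite, part (1) of the lemma shows that $\mathcal Y\to\overline{\mathcal Y}$ is an isomorphism over the complement of $\overline S$. By part (2), each connected component of $E$ maps into one of the open sets $Y_W\setminus\Sigma_\pm$. So the pull-back of $\vartheta$ vanishes on all infinitesimal neighbourhoods of $E$. By Theorem \ref{thm kst}, it comes from a class $\overline\vartheta\in K_0(\overline{\mathcal Y})$.

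\smallskip
\emph{Step 3: cycles avoiding $E$.} Every torus orbit of $Y$ is the isomorphic image of an orbit of $Y'$. Hence every subvariety of $Y\times_PW'$ is the birational image of a subvariety of $\mathcal Y$. So there is a cycle $\zeta$ on $\mathcal Y$ which pushes forward to $w!^2[Y_W]$.

Every vector bundle on $\overline{\mathcal Y}$ becomes globally generated after twisting by a very ample line bundle. Therefore $c_{d+1}(\overline\vartheta)$ is an integer polynomial, without constant term, in classes $\sigma_j(G)$, where $j\geq1$ and $G$ is globally generated. Such a class is computed by intersecting at least $\rk G$ divisors from $|\xi|$ on $\PP(G)$. We may choose $\rk G$ sections which generate $G$ at all points of $\overline S$. It follows that $c_{d+1}(\overline\vartheta)\cap\zeta$ is represented by a cycle $\sum n_iT_i$, where the $T_i\subset\mathcal Y$ are closed subvarieties of dimension $d$ disjoint from $E$.

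By part (3) of Lemma \ref{lem toric}, $N$ has a $k$-th root over each $T_i$. Hence so does $A=kh-N$. Pushing forward to $Z$ and using \eqref{eq chern}, we get
\[
\sum n_i\deg(T_i/Z)=\pm d!\,w!^2DK ,
\]
where the degree is zero if $T_i$ does not dominate $Z$. So $I_k(Z,A)$ divides $d!\,w!^2DK$. It is prime to $w!$ by Lemma \ref{lem roots}(3), and therefore it divides $K$. \qed

\subsection{Attaining the index}

\begin{prop}\label{prop cyclic}
Let $Y$ be a smooth variety of dimension $r$, and let $m$ be prime to $r!$. Let $A$ be a line bundle and $C$ an effective divisor with $A-C\in m\Pic(Y)$. Suppose that $A$ has an $m$-th root over every subvariety of $C$. Then $A$ has an $m$-th root over a cover of $Y$ of degree $m$.
\end{prop}

\begin{proof}
\emph{Step 1: we may assume that $A|_C\in m\Pic(C)$.} By Lemma \ref{lem roots}(1), the hypothesis is preserved under pull-back to a smooth birational model. So we may suppose that $C=\sum a_iE_i$ with each $E_i$ smooth. Then $A|_{E_i}\in m\Pic(E_i)$. The roots on different components need not be compatible, so we separate the components.

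Fix a multiple $m'$ of $m$ with $m'>\sum a_i$. Let $\mu$ be a birational morphism from a smooth variety which makes all the ideals $\OO(-C)+\OO(-m'E_i)$ invertible. Then
\[
\mu^*C-m'\mu^*E_i=P_i-N_i,
\]
where $P_i$ and $N_i$ are effective and disjoint, and $N_i\leq m'\mu^*E_i$. Let $C_1$ be obtained from $\mu^*C$ by reducing its coefficients modulo $m$ into $[0,m)$. Its support lies in $P_i\sqcup N_i$ for every $i$.

Given a prime divisor $G\subset C_1$, choose $i$ with $\ord_G\mu^*E_i$ maximal. Then $\ord_G\mu^*C<m'\ord_G\mu^*E_i$, so $G\subset N_i$. Hence the whole connected component of $C_1$ containing $G$ lies in $N_i$, and its reduction maps to $E_i$. By Lemma \ref{lem roots}(2), $A|_{C_1}\in m\Pic(C_1)$. We replace $C$ by $C_1$.

\smallskip
\emph{Step 2: the cover.} Let $s$ be the canonical section of $\OO(C)$, and let $C'=(r+1)C$. By Lemma \ref{lem roots}(2), there is a line bundle $J$ on $C'$ with $mJ\cong\OO(C)|_{C'}$. For $D$ sufficiently ample, we can choose sections
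\[
t_j\in H^0(C',D-jJ),\qquad 1\leq j\leq r,
\]
with no common zero, since $\dim C'<r$. By Serre vanishing we can also assume that $\sum_{j=1}^rs^jt_j^m\in H^0(C',mD)$ lifts to a section $t\in H^0(Y,mD)$.

Let $X$ be a resolution of an irreducible component of the cyclic cover $t_0^m=-t$. Its degree over $Y$ divides $m$. Over a neighbourhood of any point of $C$, after choosing compatible trivializations and lifting the $t_j$, we have
\[
\sum_{j=0}^rs^jt_j^m=s^{r+1}u
\]
for a regular function $u$. Let $G\subset X$ be a prime divisor with $\ord_Gs>0$. Some $t_j$ with $j\geq1$ is a unit at the generic point of $G$. So the least order of a term on the left is smaller than the order of the right side, and it must be attained by two terms, say those with indices $j\neq j'$. Then $(j-j')\ord_Gs\equiv0\pmod m$, and so $m$ divides $\ord_Gs$.

Thus the divisor of $s$ on $X$ is divisible by $m$, and $A$ has an $m$-th root over $X$. A further cover makes the degree exactly $m$.
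\end{proof}

\subsubsection{Proof of Theorem \ref{thm realize}}

Write $I=I_k(Z,A)$ and $m=kI$. By Lemma \ref{lem roots}(3), $m$ is prime to $(d+1)!$. It suffices to treat $K=I$, since we may afterwards replace $X$ by a cover of degree $K/I$.

Choose smooth covers $T_i\to Z$ on which $A=kL_i$, and integers $u_i\geq0$ with $\sum u_i\deg T_i\equiv I\pmod m$. By flattening \cite{RG71}, we may replace $Z$ by a smooth birational model, and the $T_i$ by their strict transforms, so that each $T_i\to Z$ is finite and flat. The $T_i$ may become singular, but the line bundles $L_i$ pull back to them.

Let $Y=\PP(\OO_Z\oplus A)$, with tautological class $\xi$ and homogeneous coordinates $x_0\in H^0(\xi)$ and $x_1\in H^0(\xi-A)$. The class $\xi$ is nef, and it is semiample if $A$ is.

Fix $i$, and choose a sufficiently ample line bundle $D_i\in I\Pic(T_i)$. Take general sections $y_j\in H^0(T_i,jL_i+D_i)$ for $0\leq j\leq d$; they have no common zero. Consider the divisor
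\[
C_i'=\Big\{\sum_{j=0}^dy_j^k\,x_0^{d-j}x_1^j=0\Big\}\in|d\xi+kD_i|
\]
on $Y\times_ZT_i$. It has the following two properties.

\begin{itemize}
\item \emph{$\xi$ has a $k$-th root over every subvariety $S'\subset C_i'$.} If $x_0$ vanishes on $S'$, then $\xi=A=kL_i$ there. If $x_1$ vanishes on $S'$, then $\xi$ is trivial there. Otherwise, let $G$ be a prime divisor on a resolution of $S'$ with $\ord_Gx_0>0$, so that $\ord_Gx_1=0$. The terms of the equation do not all vanish on $S'$, so two of them have the same finite order along $G$. As in the last proof, $k$ divides $\ord_Gx_0$.
\item \emph{Each fibre of $C_i'\to Y$ has at most $d+1$ points.} We may assume that every $jL_i+D_i$ separates any $d+2$ points of $T_i$. Then containing $d+2$ given points of a fibre is a condition of codimension $d+2$ on $(y_0,\dots,y_d)$. Such sets of points form a family of dimension at most $\dim Y=d+1$.
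\end{itemize}

Let $C_i$ be the push-forward of $C_i'$ to $Y$, and put $C=\sum u_iC_i$. By the two properties and Lemma \ref{lem roots}(1), $\xi$ has a $k$-th root over every subvariety of $C$. So $dI\xi$ has an $m$-th root over every subvariety of $C$. Moreover $C_i\equiv d(\deg T_i)\xi$, and hence $C\equiv dI\xi$, modulo $m\Pic(Y)$.

Proposition \ref{prop cyclic} gives a smooth cover $X\to Y$ of degree $m$ on which $dI\xi$ is divisible by $m$. Since $d$ is prime to $m$, we have $I\xi=mL$ for a line bundle $L$ on $X$. Thus $L\sim_\Q\xi/k$. By \eqref{eq segre}, $\xi^{j+1}$ pushes forward from $Y$ to $A^j$. Therefore
\[
f_*(L^{j+1})=m\,A^j/k^{j+1}=I(A/k)^j ,
\]
as required. \qed

\section{Local positivity at very general points}\label{sec local}

We return to the notation $B,H,n,R,\Gamma$ of Section \ref{sec LG}, and set
\begin{equation}\label{eq numbers}
e=2n(n+1)+2^{g+1}n+2,\qquad d=n+e,\qquad \Omega=(2d)! .
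\end{equation}
Let $\Lambda\subset\Q$ be the ring of fractions with denominator prime to $\Omega$. For $t\in\R$, let $\psi^t$ act on $R^j_\R$ as multiplication by $t^j$.

Theorems \ref{thm index} and \ref{thm realize} only remove large primes from denominators, so they cannot be applied to $H/2$. Most of this section is spent on producing $\Gamma$ from a $\Q$-divisor whose denominator has no small prime factor.

\begin{prop}\label{prop model}
There are a smooth variety $Z$ of dimension $d$, a surjective morphism $\pi:Z\to B$, a globally generated line bundle $A$ on $Z$, and positive integers $k,K$ with $k$ prime to $\Omega$, such that:
\begin{enumerate}
\item $\CH^*(Z)$ is torsion-free, and $K(A/k)^i\in\CH^i(Z)$ for all $i$;
\item $\pi_*\big(K(A/k)^{e+j}\big)=\Gamma_j$ for all $j\geq0$.
\end{enumerate}
\end{prop}

\subsection{Scalable vector bundles}

\begin{defn}
A \emph{scalable bundle} on $B$ is a sequence $Q=(Q_q)_{q\geq1}$ of globally generated vector bundles of the same rank with $c(Q_q)=\psi^qc(Q_1)$.
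\end{defn}

The sequence $(\OO(q))$ is an example. It is essential that the rank does not grow with $q$.

\begin{lem}\label{lem scalable}
Let $\mathcal V$ be a vector bundle on $B$. For every sufficiently large $t$, there are scalable bundles $Q^+$ and $Q^-$ of rank $n$ with
\[
c(Q_1^\pm)=c\big(\pm[\mathcal V(t)]+\lambda^\pm\big),
\]
where $\lambda^\pm\in K_0(B)$ is a sum of classes of line bundles.
\end{lem}

\begin{proof}
Call a sequence $(G_q)$ of vector bundles \emph{tame} if its rank is constant, $c_1(G_q)=O(q)$, and there is $t$ such that all $G_q(tq)$ are globally generated. Tameness is preserved by direct sums, and by tensoring with a fixed bundle. We also write $\psi^q$ for the Adams operation on $K_0(B)$, so that $c(\psi^q\theta)=\psi^qc(\theta)$.

For $\ell=2,3$ there is a finite flat morphism $\rho:B'\to B$ from a smooth variety, of degree a power of $\ell$, such that $\rho^*\mathcal V$ has a filtration with line bundle quotients $N_i$. Indeed, take a very ample class $D$ on $\PP(\mathcal V)$ of degree one on the fibres, and intersect $\rk\mathcal V-1$ general members of $|\ell^uD|$. Containing a given positive-dimensional subvariety of a fibre imposes more than $\ell^u$ conditions on such a member. So for $\ell^u>n$ the intersection is finite over $B$. It is smooth by Bertini's theorem, and on it $\mathcal V$ has a line bundle quotient. Now repeat with the kernel.

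The sequences $\rho_*(N_i^{\otimes q})$ are tame, by Kodaira vanishing and Castelnuovo--Mumford regularity. Their sum has class $[\rho_*\OO]\cdot\psi^q[\mathcal V]$. Since $[\rho_*\OO]-\deg\rho$ is nilpotent, $[\rho_*\OO]$ divides a power of $\ell$. So the two classes $[\rho_*\OO]$ generate the unit ideal of $K_0(B)$, and
\[
\psi^q[\mathcal V]=[G_q]-[G_q']
\]
for two tame sequences.

Let $r=\rk G_q'$, and let $t_0$ be such that all $G_q'(t_0q)$ are globally generated. Then $r+n$ general sections give a surjection $\OO^{r+n}\to G_q'(t_0q)$. Its kernel $M_q$ has a globally generated dual, so $M_q\otimes\det M_q^*=\bigwedge^{n-1}M_q^*$ is globally generated. Hence $G_q\oplus M_q(-t_0q)$ is tame. Its class is $\psi^q([\mathcal V]+(r+n)[\OO(-t_0)])$.

Twist this sequence by $\OO(tq)$, with $t$ large, to make it globally generated. Then add trivial summands, or divide by a general trivial subbundle, to make the rank equal to $n$. This does not change the Chern classes, and gives $Q^+$. Exchanging $G$ and $G'$ gives $Q^-$.
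\end{proof}

We fix two collections of scalable bundles.

\begin{itemize}
\item Choose bundles $\mathcal V_1,\dots,\mathcal V_{2^g}$ whose Chern characters form a basis of $R_\Q$. Apply the lemma to all of them with the same $t$, obtaining $Q_i^\pm$. Put $U=\bigoplus_i(Q_i^+\oplus Q_i^-)$. It has rank $2^{g+1}n$, and $c(U_q)\in\Z[H]$.
\item Let $G_{0,q}=\OO(q)\oplus\OO^{n-1}$. Let $G_1,\dots,G_n$ all be equal to a bundle $Q^+$ given by the lemma for $\mathcal V=\mathcal S$. Then $H$ and the Segre classes of $G_{1,1}$ generate $R$ as a ring. Hence
\begin{equation}\label{eq monomials}
\text{the products }\prod_{i=0}^n\sigma_{j_i}(G_{i,1}),\ \ 0\leq j_i\leq n,\text{ generate }R\text{ as a group.}
\end{equation}
\end{itemize}

\subsection{A family over the Lagrangian Grassmannian}\label{sec family}

All projections to $B$ will be denoted by $\pi$. Let $P$ now be the fibre product over $B$ of the bundles $\PP(G_{i,1}\oplus\OO^{n+1})$ for $0\leq i\leq n$. Let $h_i$ be their tautological classes, and put $\zeta=\Omega\sum h_i$. For positive integers $a,b$, set
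\[
\mathcal E=\OO(a)\oplus U_b\oplus\OO_P(\zeta),\qquad F=\PP(\mathcal E)\to P .
\]
The tautological class $\xi$ of $F$ is globally generated, and $F\times\PP^1$ has relative dimension $e$ over $B$.

A \emph{centre} is a pair $(W,c)$, with $W\subset F$ and $c\in\Lambda\cap(0,1]$, from the following list.
\begin{enumerate}
\item[(I)] $W=\Delta:=\PP(\mathcal E/\OO(a))$, and $c$ is arbitrary.
\item[(II)] $W=\PP(\mathcal E/Q_{i,b}^\pm)$, and $c=1$.
\item[(III)] $W=\emptyset$ or $W=W_{\mathbf m}$, and $c=1$. Here $\mathbf m\in\{0,\dots,n\}^{n+1}$, and
\[
W_{\mathbf m}=B\times\prod_i\PP^{m_i}\subset P=\PP(\OO_P(\zeta))\subset F
\]
is given by the projections of $G_{i,1}\oplus\OO^{n+1}$ onto trivial summands $\OO^{m_i+1}$.
\end{enumerate}
In each case $W$ is smooth over $B$, and $\mathcal I_W\otimes\xi$ is globally generated.

Given a finite sequence of centres $(W_\iota,c_\iota)$, with repetitions allowed, choose distinct points $p_\iota\in\PP^1$. Let $Z$ be the blow-up of $F\times\PP^1$ along all the $W_\iota\times\{p_\iota\}$, with exceptional divisors $E_\iota$. Write $\mathsf f$ for the class of a fibre over $\PP^1$, and put
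\[
\Xi=\xi+\sum_\iota c_\iota(\mathsf f-E_\iota).
\]
The class $\mathsf f-E_\iota$ is represented by an effective divisor over $p_\iota$, and $\xi+\mathsf f-E_\iota$ is globally generated. So $\Xi$ differs from $\xi$ by an effective divisor supported over the points $p_\iota$. It differs from $(1-c_\iota)\xi+c_\iota(\xi+\mathsf f-E_\iota)$ by one supported away from $p_\iota$. Hence $c_0\Xi$ is globally generated for any common denominator $c_0$ of the $c_\iota$.

The divisors $\mathsf f-E_\iota$ are disjoint, and all powers of $\xi$ push forward from $F\times\PP^1$ to zero. So \eqref{eq blowup} gives
\begin{equation}\label{eq additive}
\pi_*\frac1{1-\Xi}=\sum_\iota\gamma(W_\iota,c_\iota).
\end{equation}
Here, if $W$ has codimension $r$ in $F$ and its normal bundle has Chern roots $\nu_i$, the class $\gamma(W,c)\in R\otimes\Lambda$ is the following push-forward from $F$:
\begin{equation}\label{eq gamma}
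\gamma(W,c)=\pi_*\left(\frac{c}{(1-\xi)^2}-\frac{c^{r+1}[W]}{(1-\xi)^2\prod_{i=1}^r(1-\xi+c\nu_i)}\right).
\end{equation}

The centres of type (III) will give us arithmetic freedom, and those of types (I) and (II) will give positivity.

\begin{lem}\label{lem lattice}
For any $a$ and $b$, the classes $\gamma(W,1)$ of type \textup{(III)} generate the $\Lambda$-module $R\otimes\Lambda$.
\end{lem}

\begin{proof}
By Nakayama's lemma, it suffices to work modulo $\Omega$. On $W_{\mathbf m}$ we have $\xi=\zeta\equiv0$. So $\gamma(\emptyset,1)-\gamma(W_{\mathbf m},1)$ is congruent to the push-forward of the inverse total Chern class of the normal bundle of $W_{\mathbf m}$. This is
\[
\sigma(\OO(a)\oplus U_b)\prod_{i=0}^n\rho_{i,m_i},
\]
where $\rho_{i,m}$ is the coefficient of $h^m$ in $(1+h)^{m+1}\sum_j\sigma_j(G_{i,1})(1+h)^{-2n-1-j}$. Explicitly,
\[
\rho_{i,m}=(-1)^m\sum_{j=0}^n\binom{2n+j-1}{m}\sigma_j(G_{i,1}).
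\]
The matrix $\big(\binom{2n+j-1}{m}\big)_{0\leq j,m\leq n}$ has determinant $1$. So for each $i$, the $\rho_{i,m}$ generate the same group as the $\sigma_j(G_{i,1})$. Since $\sigma(\OO(a)\oplus U_b)$ is a unit of $R$, the lemma follows from \eqref{eq monomials}.
\end{proof}

\begin{lem}\label{lem interior}
There are positive integers $a,b,l$, with $l$ prime to $\Omega$, such that $\psi^l\Gamma$ lies in the interior of the cone in $R_\R$ spanned by finitely many classes $\gamma(W,c)$.
\end{lem}

\begin{proof}
Each $\gamma(W,c)$ is a universal polynomial in $aH$ and the Chern classes of the $Q_{i,b}^\pm$ and the $G_{i,1}$. Let $\Phi_{W,c}(\alpha,\beta,\delta)\in R_\R$ be the value of this polynomial at $\alpha H$, $\psi^\beta c(Q_{i,1}^\pm)$ and $\psi^\delta c(G_{i,1})$. It is continuous on $\R^3$, and
\[
\psi^{1/l}\gamma(W,c)=\Phi_{W,c}(a/l,\,b/l,\,1/l).
\]
Lying in the interior of a finitely generated cone is an open condition on the generators. So it is enough to find $\alpha,\beta>0$ such that $\Gamma$ is interior to the cone spanned by finitely many $\Phi_{W,c}(\alpha,\beta,0)$.

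\smallskip
\emph{Step 1: type \textup{(I)} with $\beta=\delta=0$.} Put $y=1-\alpha H$ and $\varrho=e-1$. Let $v>0$ be the top self-intersection of $\zeta$ on a fibre of $P\to B$. By \eqref{eq segre}, the class $(u-\xi)^{-1}$ pushes forward from $\Delta$ to $vu^{-\varrho}$, and from $F$ to $vu^{-\varrho}(u-\alpha H)^{-1}$. So the first term of \eqref{eq gamma} is $cv(y^{-2}+\varrho y^{-1})$.

The normal bundle of $\Delta$ has class $\xi-\alpha H$. For $c<1$, put $\tau=c/(1-c)$. With $z=1-\xi$, the second term of \eqref{eq gamma} is the push-forward from $\Delta$ of
\[
\frac{c^2}{z^2((1-c)z+cy)}=\frac{c}{yz^2}-\frac{1-c}{y^2z}+\frac{1-c}{y^2(z+\tau y)} .
\]
Writing $w_c=(1+\tau y)^{-\varrho}$, we find
\[
\Phi_{\Delta,c}(\alpha,0,0)=vy^{-2}\big(1-(1-c)w_c\big),\qquad \Phi_{\Delta,1}(\alpha,0,0)=vy^{-2}.
\]

For $\alpha>0$ we have $\R[H]=\R[y]/(y-1)^{n+1}$, and we work in the latter algebra. The coefficient of $(y-1)^j$ in $w_c$ is $\binom{-\varrho}{j}c^j(1-c)^\varrho$, so the $w_c$ span it. Furthermore
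\[
y^{-1}=(\varrho-1)\int_0^\infty(1+\tau y)^{-\varrho}\,d\tau .
\]
Hence a nonzero linear form which is nonnegative on all $w_c$ with $c\in\Lambda\cap(0,1)$ is positive on $y^{-1}$. So $y^{-1}$ is interior to the cone spanned by finitely many of these $w_c$. For small $\varepsilon>0$ we can therefore write
\[
1-\frac{y^2}{(y+\varepsilon)^2}=\frac{2\varepsilon}{y}+O(\varepsilon^2)=\sum_c\mu_c(1-c)w_c,
\]
with all $\mu_c>0$ and $\sum\mu_c<1$. Equivalently,
\[
\frac{v}{(y+\varepsilon)^2}=\Big(1-\sum_c\mu_c\Big)\Phi_{\Delta,1}(\alpha,0,0)+\sum_c\mu_c\Phi_{\Delta,c}(\alpha,0,0).
\]
This is a combination with positive coefficients of vectors which span $\R[H]$. Now take $\alpha=(1+\varepsilon)/2$. Then $y+\varepsilon=(1+\varepsilon)(1-H/2)$, so the left side is a positive multiple of $\Gamma$.

\smallskip
\emph{Step 2: the remaining directions.} Since $c(U_1)\in\Z[H]$, the vectors $\Phi_{\Delta,c}(\alpha,\beta,0)$ lie in $\R[H]$ for every $\beta$. Fix $\beta>0$ so small that $\Gamma$ is still interior, relative to $\R[H]$, to the cone that they span.

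For a centre of type (II), the normal bundle has Chern roots $\xi-x$, where $x$ runs over the Chern roots of $Q_{i,b}^\pm$. So \eqref{eq segre} and \eqref{eq gamma} give
\[
\gamma(W,1)=\pi_*\Big(\frac1{1-\xi}\Big)\sum_x\frac1{1-x}.
\]
Thus $\Phi_{W,1}(\alpha,\beta,0)=u_0\sum_jj!\,\beta^j\ch_j(Q_{i,1}^\pm)$, where $u_0$ is a unit of $\R[H]$ which does not depend on $W$. Modulo the subspace $\R[H]$, this equals
\[
\pm u_0\sum_jj!\,\beta^j\ch_j(\mathcal V_i(t)).
\]
These vectors come in opposite pairs and span $R_\R/\R[H]$.

Suppose that a linear form is nonnegative on all the chosen vectors of types (I) and (II), and vanishes on $\Gamma$. By the choice of $\beta$ it vanishes on $\R[H]$, and then by the last paragraph it is zero. So $\Gamma$ is an interior point.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop model}}

Fix $a,b,l$ as in Lemma \ref{lem interior}, and add the centres of type (III) to the finite list given there. Consider the linear equation
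\[
\psi^l\Gamma=\sum_{(W,c)} x_{W,c}\,\gamma(W,c).
\]
By Lemma \ref{lem interior}, it has a real solution with all entries positive. By Lemma \ref{lem lattice} it has a solution in $\Lambda$, and such solutions are then dense among the real ones. So it has a positive solution in $\Lambda$. Clear denominators and repeat each centre accordingly. By \eqref{eq additive}, we get a pair $(Z,\Xi)$ with
\[
\pi_*\frac1{1-\Xi}=N\psi^l\Gamma,
\]
where $N$ is a positive integer prime to $\Omega$.

For $q\geq1$, let $(Z_q,\Xi_q)$ be the result of the same construction, with the same sequence of centres, applied to $\OO(aq)$, $Q^\pm_{i,bq}$ and $G_{i,q}$ in place of $\OO(a)$, $Q^\pm_{i,b}$ and $G_{i,1}$. The dimension is still $d$, and every Chern class in the construction is changed by $\psi^q$. Hence
\[
\pi_*(\Xi_q^{e+j})=N(ql)^j\Gamma_j .
\]
Put $M=\Xi_q/(ql)$ and $K=(ql)^e/N$. Then
\begin{equation}\label{eq push}
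\pi_*(KM^{e+j})=\Gamma_j .
\end{equation}

By the projective bundle and blow-up formulas, $\CH^*(Z_q)$ is a free $R$-module. It has a homogeneous basis $(\beta_\nu)$, given by the same expressions for all $q$, which restricts to a basis of the Chow ring of a fibre of $\pi$. The fibres are connected of dimension $e$. So $\deg\beta_\nu\leq e$, with equality for exactly one index $\nu_0$, and $\pi_*\beta_{\nu_0}=\pm1$. The other $\beta_\nu$ push forward to zero.

In this basis, the coordinates of $\Xi_q^i$ are universal polynomials over $\Lambda$ in the Chern classes of the bundles used. Thus they have the form $\psi^q\lambda_{i\nu}$, where $\lambda_{i\nu}\in R^{i-\deg\beta_\nu}\otimes\Lambda$ does not depend on $q$. It follows that
\[
KM^i=\sum_\nu q^{\,e-\deg\beta_\nu}\,\big(l^{e-i}N^{-1}\lambda_{i\nu}\big)\,\beta_\nu .
\]
Choose $q$ prime to $\Omega$ which clears the denominators of the finitely many classes $l^{e-i}N^{-1}\lambda_{i\nu}\in R\otimes\Lambda$. Then the coefficient of $\beta_\nu$ lies in $R$ for $\nu\neq\nu_0$. The coefficient of $\beta_{\nu_0}$ is $\pm\pi_*(KM^i)$, which is $0$ or $\pm\Gamma_{i-e}$ by \eqref{eq push}. It lies in $R$ by the choice of $\kappa$.

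So all the classes $KM^i$ are integral; in particular $K$ is an integer. Let $c_0$ be a common denominator of the $c_\iota$ which is prime to $\Omega$. Then $Z=Z_q$, $A=c_0\Xi_q$ and $k=c_0ql$ have the required properties. \qed

\subsection{Seshadri constants below one}

\subsubsection{Proof of Theorem \ref{thm main}}

Take $Z,A,k,K$ from Proposition \ref{prop model}. By Theorem \ref{thm index}, $I_k(Z,A)$ divides $K$. Theorem \ref{thm realize} then gives a smooth variety $X$ of dimension $d+1$, a surjective morphism $\varphi:X\to Z\to B$ and a semiample line bundle $L$ such that
\[
\varphi_*(L^{e+1+j})=\Gamma_j\qquad(0\leq j\leq n).
\]
Taking $j=n$ shows that $L^{\dim X}>0$, so $L$ is big.

Let $x\in X$ be general, and put $b=\varphi(x)$. Then $\varphi$ is smooth at $x$. Since $V_b$ is normal, $\varphi^{-1}(V_b)$ is normal at $x$. So it has a unique component $V$ through $x$, and
\[
\dim V=e+1+g,\qquad \mult_xV=\mult_bV_b=2^{g-1}.
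\]
The cones $V_b$ are translates of one another under $Sp(2g)$. By Kleiman's transversality theorem, $\varphi^{-1}(V_b)$ has the expected dimension, so $\varphi^*[V_b]-[V]$ is an effective cycle. As $L$ is nef, \eqref{eq cone} gives
\[
\frac{L^{\dim V}\cdot V}{\mult_xV}\leq\frac{\Gamma_g\cdot V_b}{2^{g-1}}=\frac{\kappa(g+1)}{2^g}.
\]
With $\kappa\leq n+1$, the right side tends to zero as $g\to\infty$.

Whenever the right side is less than one, \eqref{eq upper} shows that $s_x(L)<1$ at a general point. The same then holds at every point. Indeed, if $\pi^*L-E$ were nef on the blow-up of one point, it would be nef on the blow-up of a very general point \cite[Proposition 1.4.14]{Laz04}. This proves the second assertion of the theorem.

For $g=6$ and $\kappa=8$, the right side is $7/8$. In this case $n=21$ and $e=3614$, so $\dim X=3636$. For larger dimensions, take $L\boxtimes\OO(1)$ on $X\times\PP^r$. \qed

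\subsection{Further discussions}

\subsubsection{Ample line bundles}
In Proposition \ref{prop cyclic}, the root is constructed on a resolution of the cyclic cover. It need not descend to the ample model, so the semiampleness of $L$ does not yield an ample example.

\begin{quest}
Is there an ample line bundle on a smooth complex projective variety whose Seshadri constant is less than one at every point?
\end{quest}

\subsubsection{Universal bounds}
We have made no attempt to minimize the dimension, and we do not know whether Conjecture \ref{conj} holds for threefolds. The failure in Theorem \ref{thm main} can be made arbitrarily large for the degrees of subvarieties. For the Seshadri constant itself, \eqref{eq upper} only gives $s_x(L)\leq(7/8)^{1/3621}$ in the first example.

\begin{quest}
Is there a constant $c>0$, independent of the dimension, such that $s_x(L)\geq c$ at a very general point for every nef and big line bundle $L$?
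\end{quest}

\end{document}
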